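\documentclass[numbers=withendperiod]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{\textsc{Example}}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\ONE}{\mathbf{1}}
\newcommand{\cC}{\mathbf{C}}
\newcommand{\cD}{\mathbf{D}}
\newcommand{\cN}{\mathbf{N}}
\newcommand{\Rep}{\mathbf{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Irr}{\operatorname{Irr}}
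\newcommand{\opp}{\mathrm{op}}
\newcommand{\cst}{\mathrm{c}}
\newcommand{\mov}{\mathrm{m}}
\newcommand{\tensor}{\otimes}

\title{Affine Tensor Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study tensor categories with an algebraic variety of simple objects, assuming neither semisimplicity nor smoothness. The main examples are the representation categories of finitely generated Hopf algebras which satisfy a polynomial identity. We show that every such category is automatically noetherian. We deduce that a Hopf algebra with a polynomial identity is noetherian if and only if it is finitely generated, which settles a problem of Wu and Zhang. We then prove a structure theorem for these Hopf algebras over $\IC$: the representation category is Morita equivalent to a group-graded extension of a tensor category with countably many simple objects. Up to finite index, the grading group is an algebraic group modulo a finitely generated central subgroup.
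\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The finite-dimensional modules over a Hopf algebra $H$ form a tensor category $\Rep(H)$. When $H$ is infinite-dimensional, its simple objects typically move in families. For the group algebra of $\IZ$ they are the points of $\IC^\times$. For the group algebra of an extension
\[ \IZ^n \to \Gamma \to F \]
with $F$ finite, they lie over the orbifold $[(\IC^\times)^n/F]$.

Weis~\cite{Weis} took these examples as a model for his \emph{orbifold tensor categories}; an operator algebraic relative is developed in~\cite{Marin}. His definition postulates that the category is semisimple and that its simple objects vary over an orbifold. All the examples he constructs are assembled from a Lie group and finite data. This raises two questions. How much regularity of the space of objects is forced by the tensor product alone? And does every continuous family of simple objects come from a group, once one allows Morita equivalence? In physics, the second question appears as the search for continuous symmetries which stay non-invertible under gauging~\cite{DSZ}.

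In this note we take up both questions in the algebraic setting, with neither of the two postulates. An algebra is \emph{affine} if it is finitely generated, and \emph{PI} if it satisfies a polynomial identity. The simple modules over an affine PI algebra $A$ have bounded dimension, so they are parameterised by a variety. An \emph{affine tensor category} is a tensor structure with duals on the finite-dimensional modules over such an algebra (Definition~\ref{def:affine}). Besides the groups above, the examples include all finite tensor categories, enveloping algebras of finite-dimensional Lie algebras in positive characteristic, and the De Concini--Kac quantum groups at roots of unity~\cite{DKP}. In the last example, tensor products of simple objects fail to be semisimple.

An affine PI algebra can be badly behaved. It need not be noetherian or have enough finite-dimensional modules, and one simple module may have extensions with a continuum of others. Our first theorem shows that a tensor product excludes all of this. It extends the following classical statement, due to Hilbert and Molnar~\cite{Molnar}:
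\begin{lem*}
A commutative Hopf algebra is noetherian if and only if it is affine.
\end{lem*}
The result is proved over an arbitrary field (Theorems~\ref{thm:noetherian} and~\ref{thm:molnar}):
\begin{thm*}[Automatic Finiteness]
The algebra underlying an affine tensor category is noetherian. A PI Hopf algebra is noetherian if and only if it is affine.
\end{thm*}
We also show that every PI Hopf algebra has bijective antipode and is faithfully flat over all its Hopf subalgebras.

The problem of comparing the two finiteness conditions goes back to Wu and Zhang~\cite{WZ}; see also the surveys~\cite{Brown07,Goodearl}. The existing theory of PI Hopf algebras~\cite{BG,Brown98,WZ} assumes both, and either assumption may now be dropped. For instance, by~\cite{WZ}, every affine PI Hopf algebra is Gorenstein and Cohen--Macaulay.

We turn to the second question. Brown~\cite{Brown98} asked whether an affine noetherian PI Hopf algebra is always a finite module over a normal commutative Hopf subalgebra, that is, over the functions on an algebraic group. This holds for complex group algebras~\cite{IP} and for quantum groups at roots of unity~\cite{DKP}, but Gelaki and Letzter~\cite{GL} found a counterexample. Our main theorem shows that an algebraic group is nevertheless always present (Theorem~\ref{thm:structure}):
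\begin{thm*}[Structure]
Let $H$ be an affine PI Hopf algebra over $\IC$ whose variety of simple modules has dimension $n$. There is a simple algebra $B\in\Rep(H)$ whose tensor category of bimodules has a faithful grading
\[ \cD=\bigoplus_{u\in U}\cD_u \]
with the following properties.
\begin{enumerate}
\item The simple objects of $\cD_e$ are the composition factors of the tensor powers of a single object.
\item The group $U$ has a finite index subgroup $G/\Lambda$, where $G$ is an algebraic group of dimension $n$, and $\Lambda$ is a finitely generated normal subgroup which commutes with the identity component of $G$.
\end{enumerate}
\end{thm*}
Each $\cD_u$ has countably many simple objects, so $G$ accounts for all continuous parameters. Examples~\ref{ex:dihedral} and~\ref{ex:lattice} illustrate the roles of $B$ and $\Lambda$. The theorem does not classify the discrete part $\cD_e$. We prove it only for Hopf algebras, because we rely on a projectivity theorem of Skryabin~\cite{Skr07}.

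Both proofs transport information away from a generic point. For the first, we find one small left ideal which is finite over a commutative ring, and show that its translates generate the whole algebra. This is modelled on Sweedler's theorem that a Hopf algebra with a non-zero finite-dimensional left ideal is finite-dimensional~\cite{Sweedler}, and on Skryabin's use of the action of the finite dual~\cite{Skr21}. Translation by finite-dimensional modules is also the main tool in~\cite{BG,WZ,RWZ}.

For the second, we take a generic simple module $Y$ and obtain $B$ from the part of $Y\tensor Y^*$ which does not move with $Y$. The grading is a variant of the universal grading of Gelaki and Nikshych~\cite{GN}. The group $G$ is extracted from the field automorphisms which carry a generic object to a translate of itself. This follows the pattern of the group chunk theorem of Weil and Hrushovski. Galois theory at the generic point of a PI comodule algebra was used earlier by Etingof~\cite{Etingof}.

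In Section~\ref{sec:affine}, we define affine tensor categories and isolate their homogeneity. Section~\ref{sec:finite} contains the proof of Automatic Finiteness. In Section~\ref{sec:generic}, we study generic objects and construct $B$. The grading and the algebraic group are built in Section~\ref{sec:structure}. The results we quote are stated in Appendix~\ref{app:background}, and are referred to by labels such as (P1).

\section{Affine Tensor Categories}
\label{sec:affine}
Let $k$ be a field. For an algebra $A$, we write $\Rep(A)$ for the category of finite-dimensional left modules. Noetherian means left and right noetherian. A simple object \emph{occurs} in $M$ if it is a composition factor of $M$.

In a monoidal category, $V^*$ denotes the dual with evaluation $V^*\tensor V\to\ONE$ and coevaluation $\ONE\to V\tensor V^*$. The dual on the other side is ${}^*V$, and the category is \emph{autonomous} if both always exist. We constantly use the adjunctions
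\begin{equation}
\label{eq:adj}
\Hom(V\tensor Y,Z)\cong\Hom(V,Z\tensor Y^*),\qquad
\Hom(W,V\tensor Z)\cong\Hom(V^*\tensor W,Z).
\end{equation}

\subsection{Definition and Examples}
\begin{defn}
\label{def:affine}
An \emph{affine tensor category} consists of
\begin{itemize}
\item an affine PI algebra $A$,
\item an autonomous linear monoidal structure on $\Rep(A)$ with simple unit,
\item a linear monoidal functor $V\mapsto A_V$ from $\Rep(A)$ to $A$-bimodules, with natural isomorphisms $V\tensor W\cong A_V\tensor_A W$.
\end{itemize}
\end{defn}
The last item says that tensoring with $V$ is algebraic: it may be applied to any module, and in particular to any family of finite-dimensional modules.

\begin{ex}
The affine PI algebra
\[ \begin{pmatrix} k[x] & k[x,y]\\ 0 & k[y]\end{pmatrix} \]
has two affine lines of simple modules, and every point of one line has an extension with every point of the other. It is not noetherian. So a smooth variety of simple objects does not by itself imply finiteness.
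\end{ex}

\begin{prop}
\label{prop:hopf}
If $H$ is an affine PI Hopf algebra over an algebraically closed field, then $\Rep(H)$ is an affine tensor category.
\end{prop}
\begin{proof}
Put $H_V=V\tensor H$, with the diagonal left action and the right action on the second factor. It remains to check that both duals exist, as we have not assumed the antipode $S$ to be bijective. The dual $V^*$ is given by the self-map $\rho\mapsto(\rho\circ S)^t$ of the variety of algebra maps $H\to \mathrm{Mat}_d(k)$. This morphism is injective, since $\rho$ is the convolution inverse of $\rho\circ S$. By the Ax--Grothendieck theorem it is surjective. Hence every object is of the form $V^*$, and has a dual on the other side.
\end{proof}

\subsection{Homogeneous Algebras}
\begin{defn}
An algebra $A$ is \emph{homogeneous} if there is a class $\mathscr{T}$ of $A$-bimodules, called \emph{translations}, such that:
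\begin{enumerate}
\item Every $P\in\mathscr{T}$ is finitely generated projective on each side.
\item $\mathscr{T}$ contains $A$ and is closed under $\oplus$, $\tensor_A$, and the two duals $\Hom_A(P,A)$ and $\Hom_{A^\opp}(P,A)$.
\item For all $W,Z\in\Rep(A)$ with $Z$ simple, $W$ is a subquotient of $P\tensor_A Z$ for some $P\in\mathscr{T}$.
\end{enumerate}
\end{defn}
Note that $P\tensor_A-$ has left adjoint $P'\tensor_A-$, where $P'=\Hom_{A^\opp}(P,A)$ is again a translation.

\begin{lem}
\label{lem:homog}
The algebra underlying an affine tensor category is homogeneous.
\end{lem}
\begin{proof}
Take the bimodules $A_V$ as translations. Monoidal functors preserve duals, which gives the first two conditions. The evaluation $Z^*\tensor Z\to\ONE$ is onto because $\ONE$ is simple. So $W$ is a quotient of $(W\tensor Z^*)\tensor Z$.
\end{proof}

Let $I_A$ be the intersection of all ideals of finite codimension in $A$. We call $A$ \emph{residually finite-dimensional} if $I_A=0$.

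\begin{lem}
\label{lem:opp}
If $A$ is homogeneous, then so are $A^\opp$ and $A/I_A$.
\end{lem}
\begin{proof}
The linear dual of $P\tensor_A Z$ is $\Hom_k(Z,k)\tensor_A P'$. So the third condition also holds for right modules, and $A^\opp$ is homogeneous.

Write $I=I_A$. The module $A/I$ embeds in a product of finite-dimensional modules. The functor $P\tensor_A-$ is exact and preserves both products and finite-dimensional modules. Hence $I$ kills $P/PI$, that is, $IP\subset PI$. By symmetry $IP=PI$. The bimodules $P/IP$ now form a class of translations for $A/I$.
\end{proof}

\section{Automatic Finiteness}
\label{sec:finite}
In this section we show that a homogeneous affine PI algebra is noetherian. We then prove the converse statement for Hopf algebras.

\subsection{Small Modules}
\begin{defn}
An $A$-module is \emph{small} if it carries a commuting action of an affine commutative algebra $T$ over which it is finitely generated.
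\end{defn}
One may think of a small module as a coherent family of finite-dimensional modules over $\operatorname{Spec}T$.

\begin{lem}
\label{lem:small}
Every non-zero affine PI algebra $A$ has a non-zero small left ideal.
\end{lem}
\begin{proof}
Let $M$ be a non-zero left ideal with annihilator $\mathfrak{a}$. By (P1), there are primes $\mathfrak{p}_i\supset\mathfrak{a}$ with $\mathfrak{p}_1\cdots\mathfrak{p}_r\subset\mathfrak{a}$. So some prime containing $\mathfrak{a}$ kills a non-zero left ideal.

Choose $\mathfrak{p}$ maximal among the primes which kill a non-zero left ideal, and pick $x\neq0$ with $\mathfrak{p}x=0$. Put $R=A/\mathfrak{p}$. By the first paragraph and maximality, every non-zero submodule of $Ax$ is a faithful $R$-module. In particular, $Ax$ is torsion-free over the centre of $R$. It therefore embeds in $Q\tensor_R Ax$, where $Q$ is the ring of central fractions of $R$.

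By (P2), there is a ring $R\subset R'\subset Q$ which is finite over an affine central subalgebra $T$ and shares a non-zero ideal $\mathfrak{c}$ with $R$. The left ideal $J=\mathfrak{c}x\subset A$ is non-zero by faithfulness. Inside $Q\tensor_R Ax$, it is the image of the finitely generated $T$-module $\mathfrak{c}$ under the $Q$-linear map $q\mapsto q\tensor x$. Thus $J$ is small.
\end{proof}

\begin{lem}
\label{lem:quotient}
Suppose the left module $A$ is a quotient of a small module. Then $A\tensor R$ is right noetherian for every right noetherian algebra $R$.
\end{lem}
\begin{proof}
Let $M\to A$ be onto, with $M$ finitely generated over $T$, and let $\pi:M\tensor R\to A\tensor R$ be the induced map. By the Hilbert basis theorem, $M\tensor R$ is a noetherian right $T\tensor R$-module. A right ideal $\mathfrak{a}\subset A\tensor R$ defines a submodule $\mathfrak{a}(M\tensor R)$, from which it is recovered as
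\[ \pi\big(\mathfrak{a}(M\tensor R)\big)=\mathfrak{a}. \]
So ascending chains of right ideals terminate.
\end{proof}

\subsection{Translating a Small Ideal}
\begin{prop}
\label{prop:translate}
Let $A$ be a homogeneous affine PI algebra which is residually finite-dimensional, and let $J\neq0$ be a left ideal. Then $A$ is a quotient of $P\tensor_A J$ for some translation $P$.
\end{prop}
\begin{proof}
Let $\mathfrak{t}$ be the sum of the images of all module maps $P\tensor_A J\to A$ with $P\in\mathscr{T}$. It is a two-sided ideal containing $J$. A module $M$ is killed by $\mathfrak{t}$ precisely when every composite
\[ P\tensor_A J\to F\to M \]
with $P\in\mathscr{T}$ and $F$ projective is zero.

This property passes from $M$ to $P_1\tensor_A M$ for any translation $P_1$. Indeed, a composite $P\tensor_A J\to F\to P_1\tensor_A M$ is adjoint to a composite
\[ (P_1'\tensor_A P)\tensor_A J\to P_1'\tensor_A F\to M, \]
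whose middle term is projective.

Suppose $\mathfrak{t}\neq A$. Then $\mathfrak{t}$ kills a simple module $Z$, which is finite-dimensional by (P1). It therefore kills all translates of $Z$, and by homogeneity all finite-dimensional modules. This forces $\mathfrak{t}=0$, a contradiction. Hence $1\in\mathfrak{t}$. Only finitely many maps are needed to reach $1$, and we take their direct sum.
\end{proof}

\begin{thm}
\label{thm:noetherian}
A homogeneous affine PI algebra $A$ is noetherian. In particular, this holds for the algebra underlying an affine tensor category.
\end{thm}
\begin{proof}
Put $I=I_A$ and $\bar A=A/I$. By Lemma~\ref{lem:opp}, Proposition~\ref{prop:translate} applies to $\bar A$. Take for $J$ the small left ideal of Lemma~\ref{lem:small}. A translate of $J$ is again small, since translations are finitely generated on the right. By Lemma~\ref{lem:quotient}, $\bar A$ is right noetherian. The same argument applies to $\bar A^\opp$. A further application of Lemma~\ref{lem:quotient}, with $R=\bar A^\opp$, shows that finitely generated $\bar A$-bimodules are noetherian.

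It remains to prove $I=0$. Let $\Omega$ be the kernel of the multiplication $A\tensor A\to A$. It is generated as a bimodule by the elements $a\tensor1-1\tensor a$, where $a$ runs over a finite set of generators of $A$. The sequence
\[ 0\to\Omega\tensor_A\bar A\to A\tensor\bar A\to\bar A\to0 \]
is exact, and its middle term is a free left $A$-module. This yields an embedding of bimodules
\[ I/I^2\cong\Tor_1^A(\bar A,\bar A)\hookrightarrow\bar A\tensor_A\Omega\tensor_A\bar A. \]
So $I/I^2$ is a finitely generated bimodule.

The ideal $I$ kills all simple modules, so it is nilpotent by (P1). If $I\neq0$, then $I\neq I^2$, and there is an ideal $I'\subset I$ such that $I/I'$ is a simple bimodule. The algebra $A\tensor A^\opp$ is affine PI by (P3), so $I/I'$ is finite-dimensional. Then $A/I'$ is noetherian, and hence residually finite-dimensional by (P4). This means $I\subset I'$, a contradiction.
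\end{proof}

\begin{cor}
\label{cor:hopfnoeth}
An affine PI Hopf algebra over any field is noetherian and residually finite-dimensional, and its antipode is bijective.
\end{cor}
\begin{proof}
Being noetherian descends along field extensions, so the first claim follows from Proposition~\ref{prop:hopf} and Theorem~\ref{thm:noetherian}. The others follow from (P4) and (S1).
\end{proof}

\subsection{The Converse for Hopf Algebras}
To generate a Hopf subalgebra from a finite set, one has to apply the antipode again and again. We show that this process stops in the presence of a polynomial identity.

\begin{prop}
\label{prop:local}
Every PI Hopf algebra $H$ is the directed union of its affine Hopf subalgebras.
\end{prop}
\begin{proof}
Any finite subset of $H$ lies in the span of the entries of the coefficient matrix $u_0$ of a finite-dimensional comodule. Put
\[ u_{m+1}=S(u_m)^t=(u_m^{-1})^t, \]
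and let $A_m$ be the bialgebra generated by the entries of $u_0,\dots,u_m$. We may assume $H=\bigcup_m A_m$. It suffices to show that $u_m$ is invertible over $A_m$ for some $m$, since then $S(A_m)\subset A_m$. This is insensitive to the base field, and $H$ has countable dimension. So we may assume that $k$ is uncountable and algebraically closed, and that all data are defined over a countable algebraically closed subfield $k_0$.

The inverse of a matrix over $k$ is a polynomial in that matrix. It follows that a finite-dimensional module over $A_m$ or $H$ is determined by its restriction to $A_0$, and has the same submodules. For the same reason, $S(H)$ and $H$ have the same image in any finite-dimensional representation. So the dual of a simple $H$-module is simple. As in Proposition~\ref{prop:hopf}, it determines the original module.

Let $X$ be the variety of simple $A_0$-modules, and $X_m\subset X$ the constructible subset of those which extend to $A_m$. Then $X_\infty=\bigcap_m X_m$ is the set of finite-dimensional simple $H$-modules. Its closure $\Sigma$ is defined over $k_0$. Put $n=\dim\Sigma$. Each $X_m$ contains a dense subset of $\Sigma$, hence a dense open subset defined over $k_0$. So all points of $\Sigma$ of transcendence degree $n$ over $k_0$ lie in $X_\infty$.

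We claim that $Z\in X$ lies in $X_\infty$ if and only if
\begin{itemize}
\item[$(*)$] there are $V,W\in\Sigma$, each of transcendence degree $n$ over $k_0(Z)$, such that $\Hom_{A_0}(W\tensor V,Z)\neq0$.
\end{itemize}
If $(*)$ holds, then $V$ and $W$ are $H$-modules, and so is the quotient $Z$ of $W\tensor V$. Conversely, let $Z\in X_\infty$. Choose $V\in\Sigma$ of transcendence degree $n$ over $k_0(Z)$, and a simple submodule $W\subset Z\tensor V^*$. By~\eqref{eq:adj}, there are non-zero maps $W\tensor V\to Z$ and $Z^*\tensor W\to V^*$. The second shows that $Z$ and $W$ leave only finitely many possibilities for $V$. So $V$ is algebraic over $k_0(Z,W)$, and $W$ has transcendence degree $n$ over $k_0(Z)$. This proves the claim.

Condition $(*)$ says that the set $\{(V,W)\in\Sigma^2:\Hom_{A_0}(W\tensor V,Z)\neq0\}$ has an irreducible component both of whose projections have dimension $n$. This is a constructible condition on $Z$, so $X_\infty$ is constructible. The sets $X_m\setminus X_\infty$ are then constructible, decreasing, and have empty intersection. As $k$ is uncountable, $X_m=X_\infty$ for some $m$.

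Now $u_m$ acts invertibly in every simple module over the matrix ring of $A_m$. It lies in no maximal left ideal of that ring, so its inverse has entries in $A_m$.
\end{proof}

\begin{thm}
\label{thm:molnar}
Let $H$ be a PI Hopf algebra over a field. Then $H$ has bijective antipode and is faithfully flat over every Hopf subalgebra. It is left or right noetherian if and only if it is affine.
\end{thm}
\begin{proof}
Bijectivity of the antipode follows from Proposition~\ref{prop:local} and Corollary~\ref{cor:hopfnoeth}. An inclusion $H'\subset H$ of Hopf algebras is a directed union of inclusions $H_i'\subset H_i$ of affine ones. By Corollary~\ref{cor:hopfnoeth} and (S3), each $H_i/H_i'$ is flat over $H_i'$. Hence $H/H'$ is flat over $H'$, which is faithful flatness of $H$.

Affine implies noetherian by Corollary~\ref{cor:hopfnoeth}. For the converse, the antipode lets us assume that $H$ is right noetherian. Then its augmentation ideal is $H^+=H_1^+H$ for some affine Hopf subalgebra $H_1$. The canonical isomorphism
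\[ H\tensor_{H_1}H\cong H\tensor(H/H_1^+H),\qquad x\tensor y\mapsto xy_{(1)}\tensor y_{(2)}, \]
shows that multiplication $H\tensor_{H_1}H\to H$ is bijective. Thus $H\tensor_{H_1}(H/H_1)=0$, and $H=H_1$ by faithful flatness.
\end{proof}

\section{Generic Objects}
\label{sec:generic}
From now on $k=\IC$, and $K$ denotes an algebraically closed extension of $\IC$. The aim of this section is to replace $\Rep(H)$ by a Morita equivalent category in which the products $F\tensor F^*$, for $F$ simple, involve only finitely many simple objects in total.

\subsection{Constant Parts}
Let $A$ be an affine noetherian PI algebra whose variety of simple modules has dimension $n$. We write $\Rep(A)_K$ for the category of $A\tensor K$-modules of finite dimension over $K$. A simple object $Z$ has a field of definition $\IC(Z)\subset K$, see (P5).

\begin{defn}
A simple object $Z\in\Rep(A)_K$ is \emph{constant} if $\IC(Z)=\IC$, that is, if it comes from $\Rep(A)$. It is \emph{generic} if $\IC(Z)$ has transcendence degree $n$. An arbitrary object is \emph{constant} if all its composition factors are, and \emph{moving} if none of them is.
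\end{defn}

The following lemma is where the noetherian property enters.
\begin{lem}
\label{lem:split}
\begin{enumerate}
\item There are no non-split extensions between constant and moving objects. Hence every object splits naturally as $M=M^\cst\oplus M^\mov$, with $M^\cst$ constant and $M^\mov$ moving.
\item A simple object $V\in\Rep(A)$ has non-split extensions with only finitely many simple objects.
\end{enumerate}
\end{lem}
\begin{proof}
Let $V\in\Rep(A)$, and let $Z$ be a moving simple object with annihilator $\mathfrak{p}\subset A$. Then $A/\mathfrak{p}$ is an infinite-dimensional prime algebra, and $Z$ is a module over its simple artinian ring of fractions. So $Z$ is injective over $A/\mathfrak{p}$, and has no non-zero $A$-submodule of finite dimension over $\IC$. By injectivity,
\[ \Ext^1_{A\tensor K}(V\tensor K,Z)\cong\Ext^1_A(V,Z)\cong\Hom_{A/\mathfrak{p}}\big(\Tor_1^A(A/\mathfrak{p},V),Z\big). \]
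The right module $A/\mathfrak{p}$ has a resolution by finitely generated free modules. Hence the $\Tor$-group is finite-dimensional, and the right hand side vanishes. Extensions in the other direction are excluded by taking linear duals and replacing $A$ by $A^\opp$.

Suppose $V$ has non-split extensions with infinitely many non-isomorphic simple modules. We may assume these have the same dimension and the extensions go in the same direction. Their ultraproduct along a non-principal ultrafilter is a moving simple object over an ultrapower of $\IC$. It has a non-split extension with $V$, contradicting the first part.
\end{proof}

\subsection{The Algebra of a Generic Object}
Fix an affine PI Hopf algebra $H$ and write $\cC=\Rep(H)$. By Corollary~\ref{cor:hopfnoeth}, Lemma~\ref{lem:split} applies. In this subsection, $K$ has transcendence degree $n$.

Constant objects of $\cC_K$ are closed under tensor products and duals. If $V$ is constant and $M$ is moving, then $V\tensor M$ and $M\tensor V$ receive no non-zero maps from constant objects, by adjunction. So they are moving.

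By (P5), the generic simple objects form finitely many orbits under $\Aut(K/\IC)$. This group fixes every constant simple object. Therefore the set
\[ \Phi=\{V : V\text{ occurs in }(Z\tensor Z^*)^\cst\text{ for some generic simple }Z\} \]
is finite.

Fix a generic simple object $Y$. Then $\End_K(Y)=Y\tensor Y^*$ is an algebra in $\cC_K$, and
\[ B_Y=(Y\tensor Y^*)^\cst \]
is a subalgebra. The projection $\End_K(Y)\to B_Y$ is a map of $B_Y$-bimodules. An algebra in $\cC_K$ is called \emph{simple} if it has exactly two $H$-stable ideals.

\begin{lem}
\label{lem:simple}
The algebra $B_Y$ is simple.
\end{lem}
\begin{proof}
Let $\mathfrak{a}\neq0$ be an $H$-stable ideal. Then $\mathfrak{a}Y$ is a non-zero submodule of $Y$, hence all of $Y$. So $\mathfrak{a}\End_K(Y)=\End_K(Y)$. Projecting to $B_Y$ gives $\mathfrak{a}=B_Y$.
\end{proof}

\begin{lem}
\label{lem:detect}
If $V$ is constant and $Z$ occurs in $V\tensor Y$, then $(Z\tensor Y^*)^\cst\neq0$.
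\end{lem}
\begin{proof}
For simple objects, write $Z\succ Z'$ if $(Z'\tensor Z^*)^\cst\neq0$. By~\eqref{eq:adj}, this says that $Z'$ is a quotient of $W\tensor Z$ for some constant $W$. So the relation is transitive. It holds whenever
\[ \Ext^1(Z,Z')\cong\Ext^1(\ONE,Z'\tensor Z^*) \]
is non-zero, by Lemma~\ref{lem:split}. Now $Y\succ Z$ for every simple quotient $Z$ of $V\tensor Y$. Every simple object $Z'$ in a later layer of the radical filtration satisfies $\Ext^1(Z,Z')\neq0$ for some $Z$ in the preceding layer. The claim follows by induction.
\end{proof}

If $X$ is a right module over an algebra $B$ in $\cC_K$, then the space $\End_B(X)$ of $B$-linear endomorphisms is an $H$-submodule of $X\tensor X^*$. We call $X$ \emph{simple} if it is simple in the category of right $B$-modules in $\cC_K$.

\begin{prop}
\label{prop:generic}
Let $X$ be a simple right $B_Y$-module whose underlying object is constant. Then all composition factors of $\End_{B_Y}(X)$ lie in $\Phi$.
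\end{prop}
\begin{proof}
The assignment $M\mapsto(M\tensor Y^*)^\cst$ is an exact functor from $\cC_K$ to right $B_Y$-modules. It sends $Z=X\tensor_{B_Y}Y$ to
\[ \big(X\tensor_{B_Y}\End_K(Y)\big)^\cst=X. \]
As $Z$ is a quotient of $X\tensor Y$, Lemma~\ref{lem:detect} shows that the functor kills none of its composition factors. So $Z$ is simple. It is a quotient of $V\tensor Y$ for a constant simple $V$, whence $Y\subset{}^*V\tensor Z$. Thus $\IC(Y)$ is algebraic over $\IC(Z)$, and $Z$ is generic.

The $H$-linear map $\End_{B_Y}(X)\to\End_K(Z)$, $f\mapsto f\tensor1$, is injective by the displayed formula. Its source is constant, so it lands in $(Z\tensor Z^*)^\cst$.
\end{proof}

\subsection{Specialisation}
The algebra $B_Y$ has constant composition factors, but its multiplication may vary with $Y$. We specialise it to an algebra over $\IC$.

\begin{prop}
\label{prop:special}
There is a simple algebra $B\in\cC$ such that, for every simple right $B$-module $X$ in $\cC$, all composition factors of $\End_B(X)$ lie in $\Phi$.
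\end{prop}
\begin{proof}
In a chosen basis, the structure constants of $B_Y$ lie in an affine subalgebra $R\subset K$. This gives a family of algebras over $\operatorname{Spec}R$. The points whose geometric fibre has a proper non-zero $H$-stable ideal form a closed subset, by properness of Grassmannians. It misses the generic point by Lemma~\ref{lem:simple}. Choose a point $R\to\IC$ outside it, and let $B$ be the fibre.

Extend $R\to\IC$ to a valuation ring $O$ of $K$ with residue field $\IC$. We obtain an $H$-stable $O$-order $B_O\subset B_Y$ with reduction $B$. As $K$ is algebraically closed, $O$ is henselian.

The module $X$ is a quotient of the free module $X\tensor B$. Choose a composition series of the $B_Y$-module $X\tensor B_Y$ in $\cC_K$, and intersect it with $X\tensor B_O$. The successive quotients are free of finite rank over $O$. So $X$ is a subquotient of the reduction $X_0$ of one such quotient $X_O$, whose generic fibre $X_K$ is simple and constant.

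By (S2), $X_0$ is projective over $B$. Lift it to a projective $B_O$-module, which is possible as $O$ is henselian. The lift maps to $X_O$, and the map is an isomorphism because it is one after reduction. So $X_O$ is projective. Consequently, $\End_{B_O}(X_O)$ is an $H$-stable lattice in $\End_{B_Y}(X_K)$ with reduction $\End_B(X_0)$. Comparing characters and using Proposition~\ref{prop:generic}, we see that the composition factors of $\End_B(X_0)$ lie in $\Phi$.

Finally, (S2) shows that $\Hom_B(-,-)$ is exact in each variable on $B$-modules in $\cC$. Hence $\End_B(X)$ is a subquotient of $\End_B(X_0)$.
\end{proof}

Fix such an algebra $B$, and let $\cD$ be the category of $B$-bimodules in $\cC$. It is the Morita dual of $\cC$ with respect to $B$. By (S2), each of its objects is projective over $B$ on both sides. So $\cD$ is autonomous under $\tensor_B$, its tensor product is exact, and its unit $B$ is simple.

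We have $\cD=\Rep(A)$, where $A$ is the algebra generated by $H$ and the left and right multiplications by $B$. It is a finite module over $H$ on each side, hence affine, noetherian and PI by (P3). Over any $K$, a simple bimodule $F$ is a quotient of $B\tensor V\tensor B$ for each simple $H$-submodule $V\subset F$. So $F$ and $V$ determine each other up to finitely many choices. In particular, the variety $\Irr\cD$ of simple objects of $\cD$ also has dimension $n$.

\begin{cor}
\label{cor:psi}
Let $\Psi$ be the set of simple objects of $\cD$ which occur in $F\tensor_B F^*$ for some simple $F\in\cD$. Then $\Psi$ is finite. For every $K$ and every simple $F\in\cD_K$, the composition factors of $F\tensor_B F^*$ lie in $\Psi$.
\end{cor}
\begin{proof}
The object $F\tensor_B F^*$ is the space $\End_B(F)$ of right $B$-linear maps. If $X\subset F$ is a simple right submodule, then $F$ is a quotient of $B\tensor X$. So, as an object of $\cC$, $\End_B(F)$ is a subquotient of
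\[ \End_B(B\tensor X)\cong B\tensor\End_B(X)\tensor B^*. \]
By Proposition~\ref{prop:special}, its composition factors in $\cC$ lie in a finite set independent of $F$. Only finitely many simple bimodules contain an object of that set. Thus $\Psi$ is finite.

Simple objects have bounded dimension, so the last assertion is a first-order statement about matrices with parameters in $\IC$. It holds over $\IC$, and hence over $K$.
\end{proof}

\section{The Structure Theorem}
\label{sec:structure}
From here on we work in $\cD$ and its extensions $\cD_K$, and write $\tensor$ and $\ONE$ for the tensor product and unit of bimodules.

\subsection{The Grading}
Let $K$ be arbitrary. Denote by $\cN\subset\cD_K$ the full subcategory of objects all of whose composition factors occur in tensor products of members of $\Psi\cup\Psi^*$. The double dual is a tensor autoequivalence, so it preserves $\Psi$. Hence $\cN$ is closed under duals, as well as tensor products and subquotients. By Corollary~\ref{cor:psi}, it contains $F\tensor F^*$ for every simple $F$.

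For simple objects, write $F\approx F'$ if $F'$ occurs in $Z\tensor F$ for some $Z\in\cN$.

\beg\section*{}
\begin{lem}
\label{lem:group}
The relation $\approx$ is an equivalence relation. Its classes form a group, in which $[F][F']$ is the class of every simple object occurring in $F\tensor F'$.
\end{lem}
\begin{proof}
The relation is reflexive and transitive. If $F'$ occurs in $Z\tensor F$, then $F'\tensor F^*$ is a subquotient of $Z\tensor F\tensor F^*$, and $F\tensor F'^*$ is a subquotient of $F\tensor F^*\tensor Z^*$. So both lie in $\cN$. Since $F$ is a quotient of $(F\tensor F'^*)\tensor F'$, the relation is symmetric.

Call $M\neq0$ \emph{pure} if all its composition factors are equivalent. Then $M\tensor M^*\in\cN$ by the above. Let $M$ be pure and $X$ simple, and choose a simple subobject $W\subset M\tensor X$. By~\eqref{eq:adj}, $X$ is a quotient of $M^*\tensor W$. Hence $M\tensor X$ is a quotient of $(M\tensor M^*)\tensor W$, and is pure. By induction, every tensor product of simple objects is pure.

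The class of $F\tensor X$ depends only on the class of $F$, by the definition of $\approx$. Now let $X\approx X'$. Then $X'$ occurs in $\Pi\tensor X$, where $\Pi$ is a product of objects $E\tensor E^*$ and $E^*\tensor E$ with $E$ simple. The unit occurs in $\Pi$. So $F\tensor X$ and $F\tensor X'$ are both subquotients of the pure object $F\tensor\Pi\tensor X$, and they have the same class. The product is thus well defined. It is associative, with unit $[\ONE]$ and inverses $[F^*]$.
\end{proof}

Objects in different classes may still have non-split extensions. By Lemma~\ref{lem:split}, the set $\mathscr{E}$ of simple objects $Z$ with $\Ext^1(\ONE,Z)\neq0$ is finite and consists of constant objects.

\begin{lem}
\label{lem:links}
Let $N$ be the subgroup generated by the classes of objects in $\mathscr{E}$. If $F,F'$ are simple and $\Ext^1(F,F')\neq0$, then $[F'][F]^{-1}\in N$. Moreover, $N$ is normal.
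\end{lem}
\begin{proof}
The isomorphism $\Ext^1(F,F')\cong\Ext^1(\ONE,F'\tensor F^*)$ shows that an object of $\mathscr{E}$ occurs in $F'\tensor F^*$. This is the first claim.

For normality, let $0\to Z\to M\to\ONE\to0$ be non-split, with $Z$ simple and $[Z]\neq1$. Let $F$ be simple. A splitting of
\[ 0\to F\tensor Z\to F\tensor M\to F\to0 \]
would give a lift $F^*\tensor F\to M$ of the evaluation. Such a lift is onto, as $Z$ is the only proper non-zero subobject of $M$. Then $Z$ would occur in $F^*\tensor F$, contrary to $[Z]\neq1$. Hence $\Ext^1(F,F')\neq0$ for some $F'$ occurring in $F\tensor Z$. By the first claim, $[F][Z][F]^{-1}\in N$.
\end{proof}

Let $U_K$ be the quotient of the group of classes by $N$, and put $U=U_\IC$. Let $\Xi\in\cD$ be the direct sum of the objects in $\Psi\cup\mathscr{E}$ and their duals.

\begin{prop}
\label{prop:grading}
The category $\cD_K$ is faithfully graded by $U_K$. Its simple objects of degree $e$ are those which occur in a tensor power of $\Xi$. The map $U\to U_K$ is injective, and every object with degree in $U$ is constant.
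\end{prop}
\begin{proof}
By Lemma~\ref{lem:links}, there are no extensions between simple objects of different degrees, so we obtain a grading. A simple object has degree $e$ precisely when it is equivalent to a composition factor of a product of objects in $\mathscr{E}\cup\mathscr{E}^*$. This gives the description in terms of $\Xi$. It is independent of $K$, so $U\to U_K$ is injective.

If a simple object $F'$ has the same degree as a constant simple object $F$, then $F'\tensor F^*$ has degree $e$ and is constant. So the quotient $F'$ of $(F'\tensor F^*)\tensor F$ is constant.
\end{proof}

\subsection{The Algebraic Group}
Now let $K$ have transcendence degree $n$. We give $\Aut(K/\IC)$ the topology of pointwise convergence, so that the stabiliser of a generic simple object is compact and open. This group acts on $U_K$ and fixes $U$ pointwise.

Fix a generic simple object $Y\in\cD_K$, and let $y\in U_K$ be its degree. Let $\mathscr{O}$ be the set of simple objects with degree in $Uy$. For $Z\in\mathscr{O}$, the object $Z\tensor Y^*$ is constant. Hence $\mathscr{O}$ consists exactly of the simple quotients of the objects $V\tensor Y$ with $V\in\Irr\cD$. As in the proof of Proposition~\ref{prop:generic}, these are all generic. Put
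\[ \mathscr{G}=\{\sigma\in\Aut(K/\IC):\sigma(y)\in Uy\},\qquad c(\sigma)=y\,\sigma(y)^{-1}\in U. \]
Since $\mathscr{G}$ fixes $U$, the map $c:\mathscr{G}\to U$ is a homomorphism.

\begin{lem}
\label{lem:orbits}
The group $\mathscr{G}$ has finitely many orbits on $\mathscr{O}$, and $c(\mathscr{G})$ has finite index in $U$.
\end{lem}
\begin{proof}
If $\sigma\in\Aut(K/\IC)$ maps an object of degree $uy$ to one of degree $u'y$, then $\sigma(y)=u^{-1}u'y$, so $\sigma\in\mathscr{G}$. The first claim now follows from (P5). The degree map $\mathscr{O}\to Uy$ is onto, and $\sigma(uy)=u\,c(\sigma)^{-1}y$. So $U/c(\mathscr{G})$ is a quotient of $\mathscr{O}/\mathscr{G}$.
\end{proof}

\begin{lem}
\label{lem:normal}
There is a finitely generated field $L\subset K$ of transcendence degree $n$ such that $\mathscr{N}=\Gal(K/L)$ is a normal subgroup of $\mathscr{G}$ contained in $\ker c$.
\end{lem}
\begin{proof}
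Let $\mathscr{K}=\Gal(K/\IC(Y))$ be the stabiliser of $Y$. For $\sigma\in\mathscr{G}$, the object $\sigma(Y)$ occurs in $V\tensor Y$ for some $V\in\Irr\cD$. So does its whole $\mathscr{K}$-orbit. The length of $V\tensor Y$ is bounded independently of $V$, hence the indices $[\mathscr{K}:\mathscr{K}\cap\sigma\mathscr{K}\sigma^{-1}]$ are bounded.

By (G1), $\mathscr{G}$ has a normal subgroup commensurable with $\mathscr{K}$. Its closure is compact and open. Let $\mathscr{N}$ be the intersection of this closure with the open normal subgroup $\ker c\supset\mathscr{K}$. Then $\mathscr{N}$ has a normal subgroup of finite index of the form $\Gal(K/L_1)$, with $L_1$ finite over $\IC(Y)$. Take for $L$ the fixed field of the finite quotient group acting on $L_1$.
\end{proof}

Put $G=\mathscr{G}/\mathscr{N}$. It is a subgroup of $\Aut(L/\IC)$, and $c$ descends to it.

\begin{prop}
\label{prop:algebraic}
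The group $G$ has the structure of a complex algebraic group of dimension $n$.
\end{prop}
\begin{proof}
Choose a finite surjection $p:\tilde X\to X$ of irreducible varieties such that $X$ has function field $L$, and $Y$ spreads out to a family $(Y_x)_{x\in\tilde X}$ of simple objects. As $Y$ is generic, we may shrink $X$ so that each isomorphism class appears only finitely often. For $V\in\Irr\cD$, set
\[ R_V=\{(p(x),p(x')):\Hom(V\tensor Y_x,Y_{x'})\neq0\}\subset X\times X. \]
These sets form a constructible family over $\Irr\cD$. Each has finite fibres over the first factor, hence dimension at most $n$.

Let $\xi\in X(K)$ be the point given by $L\subset K$. The members of the family lying over $\xi$ are the objects $\nu(Y)$ with $\nu\in\mathscr{N}$, and they all have degree $y$. Let $g\in\Aut(L/\IC)$, and extend it to $\sigma\in\Aut(K/\IC)$. The generic point $(\xi,\sigma\xi)$ of the graph of $g$ lies in $R_V$ if and only if
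\begin{equation}
\label{eq:graph}
\sigma\nu'(Y)\text{ is a quotient of }V\tensor\nu(Y)\text{ for some }\nu,\nu'\in\mathscr{N}.
\end{equation}
This holds for some $V$ precisely when $\sigma\in\mathscr{G}$.

So $G$ is the set of birational self-maps of $X$ whose graph is an irreducible component of the closure of some $R_V$. In a fixed projective embedding, these components have bounded degree and form a constructible family. This identifies $G$ with a constructible subset of a finite union of Chow varieties, on which composition is a constructible map. By (G2), $G$ is an algebraic group.

Condition~\eqref{eq:graph} is a constructible relation between $G$ and a subset $\mathscr{V}\subset\Irr\cD$. Each $V$ is related to finitely many $g$. Each $g$ is related to finitely many $V$, because $V\subset\sigma\nu'(Y)\tensor\nu(Y)^*$. Hence $\dim G=\dim\mathscr{V}\leq n$.

For the reverse inequality, choose representatives $Z_j$ of the finitely many orbits in $\mathscr{O}$, and write $Z_j$ as a quotient of $V_j\tensor Y$. Let $V\in\Irr\cD$. Then $V\tensor Y$ has a quotient $\sigma(Z_j)$ for some $j$ and $\sigma\in\mathscr{G}$, so $V\subset\sigma(Z_j)\tensor Y^*$. Further, $\sigma(Y)$ is a quotient of $V'\tensor Y$ for some $V'\in\mathscr{V}$. It follows that $V$ occurs in $V_j\tensor V'\tensor Y\tensor Y^*$, and hence in $V_j\tensor V'\tensor W$ for some $W\in\Psi$. Each $V'$ accounts for only finitely many $V$ in this way, so $\dim\mathscr{V}\geq n$.
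\end{proof}

\begin{lem}
\label{lem:lambda}
The kernel $\Lambda$ of $c:G\to U$ is finitely generated and commutes with the identity component of $G$. It is finite if and only if $\cD_e$ has finitely many simple objects.
\end{lem}
\begin{proof}
Let $\mathscr{O}_y$ be the set of simple objects of degree $y$. Draw an edge from $Z$ to $Z'$ if $Z'$ occurs in $\Xi\tensor Z$. Every $Z\in\mathscr{O}_y$ is a quotient of $(Z\tensor Y^*)\tensor Y$, so this graph is connected by Proposition~\ref{prop:grading}. An automorphism which maps one object of $\mathscr{O}_y$ to another fixes $y$. So the kernel of $c$ in $\mathscr{G}$ has finitely many orbits on vertices, and thus on edges.

Now $\Lambda$ acts on the connected graph $\mathscr{O}_y/\mathscr{N}$ with finite quotient. The vertex stabilisers are finite, being images of compact groups in a discrete one. Hence $\Lambda$ is finitely generated, and in particular countable. The conjugates of $\lambda\in\Lambda$ under the identity component form a countable irreducible variety, which is a point.

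The $\mathscr{N}$-orbits in $\mathscr{O}_y$ are finite, so $\Lambda$ is finite if and only if $\mathscr{O}_y$ is. The relation $\Hom(V\tensor Y,Z)\neq0$ between $V\in\Irr\cD_e$ and $Z\in\mathscr{O}_y$ has finite non-empty fibres in both directions. This gives the last claim.
\end{proof}

We have now proved the main result of this note.
\begin{thm}[Structure]
\label{thm:structure}
Let $H$ be an affine PI Hopf algebra over $\IC$, and $n$ the dimension of its variety of simple modules. There is a simple algebra $B\in\Rep(H)$ whose category of bimodules $\cD$ is autonomous and faithfully graded by a group $U$, such that:
\begin{enumerate}
\item The simple objects of $\cD_e$ are those occurring in the tensor powers of one object.
\item There is an algebraic group $G$ of dimension $n$ and a homomorphism $G\to U$ with image of finite index. Its kernel $\Lambda$ is finitely generated and commutes with the identity component of $G$.
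\item $\cD_e$ has finitely many simple objects if and only if $\Lambda$ is finite.
\end{enumerate}
\end{thm}
\begin{proof}
Take $B$ from Proposition~\ref{prop:special} and the grading from Proposition~\ref{prop:grading}. The remaining assertions are Lemma~\ref{lem:orbits}, Proposition~\ref{prop:algebraic} and Lemma~\ref{lem:lambda}.
\end{proof}

\subsection{Examples}
\begin{ex}
Let $H$ be a De Concini--Kac quantum group at a root of unity of odd order, coprime to 3 in type $G_2$. It is finite over a central Hopf subalgebra, which is the coordinate ring of a dual Poisson--Lie group~\cite{DKP}. The conclusion of the theorem holds with $B=\IC$ and $\Lambda=1$, the grading being given by generalised central characters. The simple objects of degree $e$ are those of the small quantum group.
\end{ex}

\begin{ex}
\label{ex:dihedral}
Let $H$ be the group algebra of $\IZ\rtimes\IZ/2$, whose unitary representations give one of the basic examples in~\cite{Weis}. For $z\neq\pm1$ there is a two-dimensional simple module $V_z\cong V_{1/z}$, and $V_z\tensor V_z^*$ contains $V_{z^2}$. So the neutral component of any grading on $\Rep(H)$ has uncountably many simple objects, and the Morita equivalence cannot be omitted. For $B$ the algebra of functions on $\IZ/2$, the category $\cD$ consists of the finite length sheaves on $G=\IC^\times\rtimes\IZ/2$.
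\end{ex}

\begin{ex}
\label{ex:lattice}
Let $H$ be generated by a primitive element $x$, a group-like element $g$, and an element $\psi$ with $\Delta\psi=\psi\tensor1+g\tensor\psi$, subject to
\[ g^2=1,\qquad \psi^2=0,\qquad g\psi=-\psi g,\qquad [x,g]=0,\qquad [x,\psi]=\psi. \]
It is free of rank four over $\IC[x]$. Its simple modules are one-dimensional and form the group $G=\IC\times\{\pm1\}$. There are non-split extensions between $(a,\epsilon)$ and $(a+1,-\epsilon)$. So the finest grading on $\Rep(H)$ is by $G/\Lambda$, where $\Lambda\cong\IZ$ is generated by $(1,-1)$. The same infinite chains of extensions appear in the example of Gelaki and Letzter~\cite{GL}.
\end{ex}

\appendix
\section{Background Material}
\label{app:background}
This appendix lists the results that are used without proof.

\subsection{Algebras with a Polynomial Identity}
General references are~\cite[Ch 13]{MR} and~\cite{Procesi}. Let $A$ be an affine PI algebra over a field $k$.
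\begin{itemize}
\item[(P1)] Simple $A$-modules are finite-dimensional. If $k$ is algebraically closed, their dimensions are bounded and their isomorphism classes form a finite union of varieties. The prime ideals of $A$ satisfy the ascending chain condition. The Jacobson radical is the intersection of finitely many primes, and it is nilpotent by the Razmyslov--Kemer--Braun theorem~\cite{Braun}.
\item[(P2)] If $A$ is prime, inverting its non-zero central elements yields a finite-dimensional central simple algebra $Q$ (Posner). The trace ring $A\subset A'\subset Q$ is a finite module over an affine central subalgebra, and has a non-zero ideal in common with $A$ (Schelter; see~\cite[Sec 13.9]{MR}).
\item[(P3)] A tensor product of two PI algebras is PI~\cite{Regev}. So is an algebra which is a finite module over a PI subalgebra~\cite[Sec 13.4]{MR}.
\item[(P4)] If $A$ is noetherian, it is residually finite-dimensional~\cite{Ananin}.
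\item[(P5)] Let $k\subset K$ be algebraically closed fields. Simple objects $Z\in\Rep(A)_K$ correspond to pairs of a prime $\mathfrak{p}\subset A$ and a $k$-embedding into $K$ of the centre of the ring of fractions of $A/\mathfrak{p}$. The image $k(Z)$ is finitely generated, and $Z$ can be realised over a finite extension of it. The transcendence degree of $k(Z)$ is at most the dimension $n$ of the variety of simple $A$-modules. Equality holds for at least one prime, and only for minimal primes. So if $K$ has transcendence degree $n$, the generic simple objects form finitely many orbits under $\Aut(K/k)$.
\end{itemize}

\subsection{Hopf Algebras}
The following theorems are due to Skryabin.
\begin{itemize}
\item[(S1)] An affine noetherian PI Hopf algebra has bijective antipode~\cite{Skr06}.
\item[(S2)] Let $H$ be a Hopf algebra, and $B$ a finite-dimensional $H$-module algebra with no $H$-stable ideals other than $0$ and $B$. Then every right $B$-module in $\Rep(H)$ is projective over $B$~\cite[Thm 7.6]{Skr07}. If the antipode is bijective, passing to the co-opposite Hopf algebra gives the same for left modules.
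\item[(S3)] A residually finite-dimensional noetherian Hopf algebra is faithfully flat over every noetherian Hopf subalgebra~\cite{Skr21}.
\end{itemize}

\subsection{Groups and Constructible Sets}
\begin{itemize}
\item[(G1)] Let $\mathscr{K}$ be a subgroup of a group $\mathscr{G}$. If the indices $[\mathscr{K}:\mathscr{K}\cap\sigma\mathscr{K}\sigma^{-1}]$, $\sigma\in\mathscr{G}$, are bounded, then $\mathscr{K}$ is commensurable with a normal subgroup of $\mathscr{G}$~\cite{Schlichting,BL}.
\item[(G2)] A constructible set over $\IC$ with a constructible group law is constructibly isomorphic to an algebraic group (Weil, Hrushovski, van den Dries; see~\cite{vdD} and~\cite[Thm 4.13]{Poizat}).
\end{itemize}
We also use two standard properties of constructible sets. Dimensions and irreducible components vary constructibly in families. Over an uncountable algebraically closed field, a decreasing sequence of non-empty constructible sets has non-empty intersection.

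\begin{thebibliography}{DKP92}
\bibitem[Ana92]{Ananin} A. Z. Anan'in, Representability of Noetherian finitely generated algebras, \emph{Arch. Math.} 59 (1992).
\bibitem[BG97]{BG} K. A. Brown and K. R. Goodearl, Homological aspects of Noetherian PI Hopf algebras and irreducible modules of maximal dimension, \emph{J. Algebra} 198 (1997).
\bibitem[BL89]{BL} G. M. Bergman and H. W. Lenstra, Subgroups close to normal subgroups, \emph{J. Algebra} 127 (1989).
\bibitem[Bra84]{Braun} A. Braun, The nilpotency of the radical in a finitely generated PI ring, \emph{J. Algebra} 89 (1984).
\bibitem[Bro98]{Brown98} K. A. Brown, Representation theory of Noetherian Hopf algebras satisfying a polynomial identity, \emph{Contemp. Math.} 229 (1998).
\bibitem[Bro07]{Brown07} K. A. Brown, Noetherian Hopf algebras, \emph{Turkish J. Math.} 31 (2007), supplement.
\bibitem[DKP92]{DKP} C. De Concini, V. G. Kac and C. Procesi, Quantum coadjoint action, \emph{J. Amer. Math. Soc.} 5 (1992).
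\bibitem[Dri90]{vdD} L. van den Dries, Weil's group chunk theorem: a topological setting, \emph{Illinois J. Math.} 34 (1990).
\bibitem[DSZ25]{DSZ} D. Delmastro, A. Sharon and Y. Zheng, Non-local conserved currents and continuous non-invertible symmetries, \emph{JHEP} 11 (2025) 072, arXiv:2507.22976.
\bibitem[Eti15]{Etingof} P. Etingof, Galois bimodules and integrality of PI comodule algebras over invariants, \emph{J. Noncommut. Geom.} 9 (2015).
\bibitem[GL03]{GL} S. Gelaki and E. S. Letzter, An affine PI Hopf algebra not finite over a normal commutative Hopf subalgebra, \emph{Proc. Amer. Math. Soc.} 131 (2003).
\bibitem[GN08]{GN} S. Gelaki and D. Nikshych, Nilpotent fusion categories, \emph{Adv. Math.} 217 (2008).
\bibitem[Goo13]{Goodearl} K. R. Goodearl, Noetherian Hopf algebras, \emph{Glasgow Math. J.} 55A (2013).
\bibitem[IP64]{IP} I. M. Isaacs and D. S. Passman, Groups with representations of bounded degree, \emph{Canad. J. Math.} 16 (1964).
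\bibitem[Mar25]{Marin} A. Mar\'in-Salvador, Continuous Tambara-Yamagami tensor categories, arXiv:2503.14596.
\bibitem[Mol75]{Molnar} R. K. Molnar, A commutative Noetherian Hopf algebra over a field is finitely generated, \emph{Proc. Amer. Math. Soc.} 51 (1975).
\bibitem[MR01]{MR} J. C. McConnell and J. C. Robson, \emph{Noncommutative Noetherian Rings}, American Mathematical Society, 2001.
\bibitem[Poi01]{Poizat} B. Poizat, \emph{Stable Groups}, American Mathematical Society, 2001.
\bibitem[Pro73]{Procesi} C. Procesi, \emph{Rings with Polynomial Identities}, Marcel Dekker, 1973.
\bibitem[Reg72]{Regev} A. Regev, Existence of identities in $A\otimes B$, \emph{Israel J. Math.} 11 (1972).
\bibitem[RWZ21]{RWZ} D. Rogalski, R. Won and J. J. Zhang, A proof of the Brown--Goodearl conjecture for module-finite weak Hopf algebras, \emph{Algebra Number Theory} 15 (2021).
\bibitem[Sch80]{Schlichting} G. Schlichting, Operationen mit periodischen Stabilisatoren, \emph{Arch. Math.} 34 (1980).
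\bibitem[Skr06]{Skr06} S. Skryabin, New results on the bijectivity of antipode of a Hopf algebra, \emph{J. Algebra} 306 (2006).
\bibitem[Skr07]{Skr07} S. Skryabin, Projectivity and freeness over comodule algebras, \emph{Trans. Amer. Math. Soc.} 359 (2007).
\bibitem[Skr21]{Skr21} S. Skryabin, Flatness of Noetherian Hopf algebras over coideal subalgebras, \emph{Algebr. Represent. Theory} 24 (2021).
\bibitem[Swe69]{Sweedler} M. E. Sweedler, Integrals for Hopf algebras, \emph{Ann. of Math.} 89 (1969).
\bibitem[Wei22]{Weis} C. Weis, Manifold tensor categories, arXiv:2212.04963.
\bibitem[WZ03]{WZ} Q.-S. Wu and J. J. Zhang, Noetherian PI Hopf algebras are Gorenstein, \emph{Trans. Amer. Math. Soc.} 355 (2003).
\end{thebibliography}

\end{document}
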